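# Almost-Fuchsian limit sets have dimension at most 5/3, and the curvature threshold is sharp

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose the manifold of a Kleinian surface group contains a closed minimal surface that carries its fundamental group and has principal curvatures bounded by $\kappa\le1$. We prove that the limit set is uniformly porous and has Hausdorff dimension at most $1+\frac23\kappa^2\le\frac53$, in every genus. It follows that every finitely generated subgroup of every geometric limit of such groups is geometrically finite. The threshold $\kappa=1$ is sharp: in every genus there are closed fibered hyperbolic 3-manifolds with a stable minimal fiber whose principal curvatures are bounded by $1+\varepsilon$.

## 1. Introduction

Kleinian groups are discrete torsion-free subgroups of $\mathrm{PSL}_2(\mathbb C)$. We write $\Lambda(\Gamma)$, $\Omega(\Gamma)$ and $\delta(\Gamma)$ for the limit set, the domain of discontinuity and the critical exponent. We write $\mu_0(M)$ for the bottom of the spectrum of $M=\mathbb H^3/\Gamma$.

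Let $\mathcal A(\kappa)$ be the class of Kleinian groups for which there is a minimal immersion $\Sigma\to M$ that is a homotopy equivalence and has principal curvatures in $[-\kappa,\kappa]$. Here $\Sigma$ is a closed orientable surface of any genus $g\ge2$. A group is *almost-Fuchsian* if it lies in $\mathcal A(\kappa)$ for some $\kappa<1$, and *weakly almost-Fuchsian* if it lies in $\mathcal A(1)$. These classes go back to Uhlenbeck [Uh].

### Previous results

- Sanders [Sa] proved that the domain of discontinuity of a suitably normalized almost-Fuchsian group contains a disc of definite radius. He deduced that no geometric limit of almost-Fuchsian groups is doubly degenerate. He asked whether the dimensions of their limit sets can approach $2$.
- Huang and Wang [HW] proved $\dim_H\Lambda\le1+\kappa^2$ for $\kappa<1$. This gives no information as $\kappa\to1$.
- Huang and Lowe [HL] proved that groups in $\mathcal A(1)$ are geometrically finite. By a compactness argument in each genus, they obtained $\dim_H\Lambda\le2-\epsilon(g)$ and a bound $L(g)$ on the volume of the convex core. These constants are not explicit.
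- Nguyen, Schlenker and Seppi [NSS] proved that groups in $\mathcal A(1)$ are quasi-Fuchsian.
- Breslin [Br] and Huang–Lowe [HL] proved that a minimal fiber of a fibered hyperbolic 3-manifold has a principal curvature larger than $1+\epsilon$. Here $\epsilon>0$ depends on the genus and on a lower bound for the injectivity radius. Huang and Lowe asked to what extent the injectivity radius hypothesis can be removed. Farre and Vargas Pallete [FV] proved a gap for least-area fibers along certain sequences with short geodesics.

### New results

**Theorem A.** *Let $\Gamma\in\mathcal A(\kappa)$ with $\kappa\le1$, and let $M=\mathbb H^3/\Gamma$. Then*
$$\mu_0(M)\ge1-\tfrac49\kappa^4\ge\tfrac59,\qquad \dim_H\Lambda(\Gamma)\le1+\tfrac23\kappa^2\le\tfrac53 .$$
*The convex core of $M$ has volume less than $26\pi(g-1)$.*

This improves the Huang–Wang dimension bound for every $\kappa>0$. It also replaces $\epsilon(g)$ by $1/3$, which answers Sanders's question with no restriction on the genus. We do not claim that the coefficient $2/3$ is optimal.

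**Theorem B.** *There is a universal $c>0$ such that, for every $\Gamma\in\mathcal A(1)$, every round disc of radius $\rho\le1$ in $S^2$ contains an open round disc of radius $c\rho$ lying in $\Omega(\Gamma)$.*

Thus Sanders's discs occur at every place and every scale, without normalization. The two theorems give the following strengthening of his main theorem.

**Corollary C.** *Let the Kleinian group $\Gamma$ be a geometric limit of groups $\Gamma_n\in\mathcal A(\kappa)$, where $\kappa\le1$ and the genera may be unbounded. Then $\Gamma$ satisfies the conclusion of Theorem B, and $\delta(\Gamma)\le1+\frac23\kappa^2$. Every finitely generated subgroup of $\Gamma$ is geometrically finite and has limit set of dimension at most $1+\frac23\kappa^2$.*

No result of this kind holds for any $\kappa>1$.

**Theorem D.** *Let $g\ge2$ and $\varepsilon>0$.*

1. *There is a closed hyperbolic 3-manifold fibering over the circle with a fiber of genus $g$ that is an embedded, strictly stable minimal surface with principal curvatures in $(-1-\varepsilon,1+\varepsilon)$.*
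2. *There are quasi-Fuchsian groups of genus $g$ in $\mathcal A(1+\varepsilon)$ that converge geometrically to a doubly degenerate group. The dimensions of their limit sets tend to $2$.*

So the supremum of $\dim_H\Lambda$ over $\mathcal A(\kappa)$ jumps from at most $5/3$ at $\kappa=1$ to $2$ for every $\kappa>1$. Part 1 also shows that the injectivity radius hypothesis in [Br, HL] cannot be dropped, in any genus. Our fibers are not claimed to have least area.

## 2. Preliminaries

We use the following known facts.

**(F1)** If $\delta(\Gamma)\ge1$, then $\mu_0(\mathbb H^3/\Gamma)=\delta(\Gamma)(2-\delta(\Gamma))$ [Su2]. If $\Gamma$ is non-elementary and geometrically finite, then $\dim_H\Lambda(\Gamma)=\delta(\Gamma)$ [Su1].

**(F2)** A finitely generated, geometrically infinite Kleinian group has $\delta=2$. This is Canary's theorem [Ca] combined with tameness [Ag2, CG].

**(F3)** If $\Gamma_n\to\Gamma$ geometrically, the based quotient manifolds converge smoothly on compact sets [CEG, Mc]. Transplanting compactly supported test functions gives
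$$\mu_0(\mathbb H^3/\Gamma)\ge\limsup\mu_0(\mathbb H^3/\Gamma_n).$$

We also use Uhlenbeck's normal coordinates [Uh]. Let $\Sigma$ be a complete, connected, two-sided surface immersed in a complete hyperbolic 3-manifold. Denote its metric by $I$ and its shape operator by $A$. The normal exponential map pulls the ambient metric back to
$$dr^2+I_r,\qquad I_r=I\big((\cosh r+\sinh r\,A)\,\cdot\,,(\cosh r+\sinh r\,A)\,\cdot\,\big)\tag{1}$$
on $\Sigma\times\mathbb R$. If the principal curvatures lie in $[-1,1]$, then $I_r\ge e^{-2|r|}I$. So (1) is complete and the normal exponential map is a covering. It is a diffeomorphism if the ambient manifold is $\mathbb H^3$, or if the immersion is a homotopy equivalence.

Now let $\Sigma$ be minimal, with principal curvatures $\pm\lambda$, where $\lambda\ge0$. Put
$$t=\lambda^2,\qquad K=-1-t .$$
Then $K$ is the Gauss curvature. In a conformal coordinate, $I=e^{2u}|dz|^2$ and the second fundamental form is $\operatorname{Re}(q\,dz^2)$ with $q$ holomorphic. Thus $t=e^{-4u}|q|^2$ and $K=-4e^{-2u}u_{z\bar z}$. Put
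$$F=q_z-4u_zq,\qquad G=e^{-6u}|F|^2 .$$
The function $G$ is globally defined and smooth, and equals $|\nabla\lambda|^2$ where $\lambda\neq0$. From $t_z=e^{-4u}\bar qF$ and $F_{\bar z}=Ke^{2u}q$ we obtain
$$|\nabla t|^2=4tG,\qquad \Delta t=4G-4t(1+t).\tag{2}$$
In particular, $\Delta\log\lambda=2K$ where $\lambda\ne0$.

## 3. A gradient estimate

**Proposition 1.** *Let $\Sigma$ be a closed minimal surface in a hyperbolic 3-manifold, with $t\le\tau$ for a constant $\tau\le1$. Then*
$$G\le5(\tau-t).$$
*In particular, $\lambda$ is $\sqrt5$-Lipschitz.*

*Proof.* We use a Bernstein-type maximum principle argument. Where $G>0$,
$$\begin{aligned}\Delta\log G&=6K+8e^{-2u}\operatorname{Re}\,\partial_z\Big(\frac{Ke^{2u}q}{F}\Big)\\&=14K+8\operatorname{Re}\Big[\frac qF\Big(K_z-K\Big(\frac{F_z}F-6u_z\Big)\Big)\Big].\end{aligned}$$
We have $F_z/F-6u_z=(\log G)_z-Ke^{2u}\bar q/\bar F$. For every real function $f$ we also have $\langle\nabla t,\nabla f\rangle=4G\operatorname{Re}(qf_z/F)$. Together with (2), these give
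$$G\,\Delta\log G=-(14+22t)G+8K^2t-2K\langle\nabla t,\nabla\log G\rangle.\tag{3}$$
This holds wherever $G>0$, including at zeros of $q$.

Let $\tau'=\tau+\eta$ with $0<\eta\le10^{-3}$. Let $a$ be the maximum of $G/(\tau'-t)$, and suppose $a>5$. At a maximum point, $\nabla\log G=-(a/G)\nabla t$. So (2) and (3) give
$$0\ge G\,\Delta\log\frac G{\tau'-t}=(4a-14-22t)G+4t(a+K)(a+2K).$$
Dividing by $2a$, we get
$$(\tau'-t)(2a-7-11t)+2t\Big(1-\frac{1+t}a\Big)(a-2-2t)\le0 .$$
For fixed $t$, the left side is strictly increasing in $a\ge5$. Hence
$$5(\tau'-t)(3-11t)+2t(4-t)(3-2t)<0 .$$

This is impossible for $t\le3/11$. For $3/11<t\le1$, the left side is at least
$$\begin{aligned}15-46t+33t^2+4t^3-40\eta&=(15-47t+37t^2)+t(2t-1)^2-40\eta\\&\ge\tfrac{11}{148}-\tfrac1{25}>0 .\end{aligned}$$
This contradiction shows that $a\le5$. Now let $\eta\to0$. ∎

## 4. The spectral gap

As in [HW], we estimate $\mu_0$ in normal coordinates. The difficulty is that the normal flow does not expand volume where $\lambda=1$. We compensate with a flow tangent to the equidistant surfaces, directed away from the maxima of $\lambda$.

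**Proposition 2.** *Let $\Gamma\in\mathcal A(\kappa)$ with $\kappa\le1$. Put $\tau=\kappa^2$ and $D=1+\frac23\tau$. There is a smooth vector field $X$ on $M$ with*
$$\operatorname{div}X-|X|^2\ge D(2-D),\qquad |X|\le\tfrac95 .$$

*Proof.* Identify $M$ with $\Sigma\times\mathbb R$ by (1), and set
$$T=\tanh r,\qquad p=tT^2,\qquad J=\cosh^2r-t\sinh^2r,\qquad \omega=1-\frac tJ=\frac{1-t}{1-p}.$$
Then $0\le p<1$, $p\le t$, $J=(1-p)\cosh^2r\ge1$ and $0\le\omega\le1$. The volume form is $J\,dr\,d\mathrm{area}_I$. Moreover,
$$I_r\le\cosh^2r\,(1+\sqrt p)^2I\le JN\,I,\qquad N:=\frac{2(1+p)}{1-p}.\tag{4}$$

Define positive constants
$$\alpha=\frac{6+\tau-3\tau^2}{18},\qquad\beta=\frac{12+11\tau+3\tau^2}{18},$$
so that $\alpha+\beta=D$. Define functions
$$v=\tau p,\qquad R=\frac1{24}+\frac{11}{324}v,\qquad Q=\tau R .$$
Let $X=X_1+X_2$, where
$$X_1=T(\alpha+\beta\omega)\,\partial_r,\qquad X_2=-\frac QJ\,\nabla t .$$
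Here $\nabla t$ is the gradient for the fixed metric $I$ on $\Sigma$. The two summands are orthogonal.

**The normal part.** We have $\partial_rJ=2T\omega J$ and $\partial_r\omega=2T\omega(1-\omega)$. Hence
$$\operatorname{div}X_1=(1-T^2)(\alpha+\beta\omega)+2DT^2\omega .$$
Write $m=1-\omega=t/J$, so that $\alpha+\beta\omega=D-\beta m$. Then
$$\begin{aligned}\operatorname{div}X_1-|X_1|^2-D(2-D)={}&(1-T^2)\big(D(D-1)-\beta m\big)\\&+T^2m\big(2D(\beta-1)-\beta^2m\big).\end{aligned}$$
Multiply by $J$ and use $J(1-T^2)=1-p$, $JT^2m=p$ and $(1-p)m=t-p$. This gives
$$J\big(\operatorname{div}X_1-|X_1|^2-D(2-D)\big)=D(D-1)-\beta t-\alpha(1+\alpha)p+\beta^2(1-t)\frac p{1-p}.\tag{5}$$

**The tangential part.** For fixed $r$, we have $J\operatorname{div}X_2=-\operatorname{div}_I(Q\nabla t)$. By (2) and (4),
$$J\operatorname{div}X_2=4t(1+t)Q-4G\tau\Big(\frac1{24}+\frac{22}{324}v\Big),\qquad J|X_2|^2\le4tGQ^2N.\tag{6}$$

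**Combining the two parts.** Put $\sigma=\tau-t\ge0$. Proposition 1 gives $G\le5\sigma$. Also $t(1+t)\ge\tau(1+\tau)-3\sigma$. So (5) and (6) yield
$$J\big(\operatorname{div}X-|X|^2-D(2-D)\big)\ge E_0+\sigma E_1,$$
where
$$\begin{aligned}E_0&=D(D-1)-\beta\tau+4\tau(1+\tau)Q-\alpha(1+\alpha)p+\beta^2(1-\tau)\frac p{1-p},\\ E_1&=\beta+\beta^2\frac p{1-p}-\tau\Big(\frac43+\frac{143}{81}v\Big)-20tQ^2N .\end{aligned}$$
We show that both are nonnegative.

The value of $E_0$ at $p=0$ is $D(D-1)-\beta\tau+\tau^2(1+\tau)/6$, which vanishes by the choice of $\beta$. Using $p/(1-p)\ge p$, we get
$$\begin{aligned}E_0&\ge p\Big[\beta^2(1-\tau)-\alpha(1+\alpha)+\frac{11}{81}\tau^3(1+\tau)\Big]\\&=\frac{p\,\tau(1-\tau)}{324}\big(90+108\tau+31\tau^2+9\tau^3\big)\ge0 .\end{aligned}$$

For $E_1$, note that
$$\beta-\tfrac{13}9\tau=\tfrac16(1-\tau)(4-\tau)\ge0 .$$
Put $w=\tau p/(1-p)$. Then $w\ge v/(1-v)$ and $t\tau N\le2+4w$. Therefore
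$$E_1\ge\tau\Big[\frac19-\frac{143}{81}v-40R^2+\Big(\frac{169}{81}-80R^2\Big)w\Big].$$
Since $R\le49/648$, the coefficient of $w$ is positive. Replacing $w$ by $v/(1-v)$ gives
$$E_1\ge\tau\,\frac{2187+1431v+84304v^2-2420v^3}{52488\,(1-v)}\ge0,$$
because $0\le v<1$. This proves the divergence inequality.

Finally, $|X_1|\le D\le5/3$. Since $G\le5(1-p)$, (6) gives $|X_2|^2\le80Q^2$. So
$$|X|^2\le\frac{25}9+80\Big(\frac{49}{648}\Big)^2<\frac{81}{25}.\qquad∎$$

*Proof of Theorem A.* For $f\in C_c^\infty(M)$, integration by parts gives the classical inequality
$$0\le\int_M|\nabla f+fX|^2=\int_M|\nabla f|^2-\int_M(\operatorname{div}X-|X|^2)f^2 .$$
Hence $\mu_0(M)\ge D(2-D)=1-\frac49\kappa^4$. The group $\Gamma$ is quasi-Fuchsian by [NSS], so (F1) gives $\dim_H\Lambda(\Gamma)=\delta(\Gamma)\le D$.

If $\Gamma$ is Fuchsian, its convex core $C$ has volume zero. Otherwise $C$ is a compact convex domain, and its boundary consists of two pleated surfaces, each of area $4\pi(g-1)$ [Th, Chapter 8]. The divergence theorem gives
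$$\tfrac59\operatorname{vol}(C)\le\tfrac95\cdot8\pi(g-1).$$
Thus $\operatorname{vol}(C)<26\pi(g-1)$. ∎

## 5. Porosity and geometric limits

Let $\Gamma\in\mathcal A(1)$, and let $\widetilde\Sigma\subset\mathbb H^3$ be the invariant minimal plane. It is complete and simply connected, with curvature in $[-2,-1]$. Distances between its points are intrinsic throughout this section. For $y\in\widetilde\Sigma$, Laplacian comparison shows that
$$\psi_y=\log\cosh\big(d(y,\cdot)/\sqrt2\big)\quad\text{satisfies}\quad\Delta\psi_y\le1.\tag{7}$$

Fix $x\in\mathbb H^3$ and let $V=\cosh d_{\mathbb H^3}(x,\cdot)$ on $\widetilde\Sigma$. Let $o$ be the point of $\widetilde\Sigma$ nearest to $x$, and put $V_0=V(o)$. Then $|\nabla V|\le V$, and minimality gives $\Delta V=2V$.

In the hyperboloid model, $V=-\langle x,\cdot\rangle$. The unit normal $\nu$ satisfies $\langle x,\nu\rangle^2=V^2-1-|\nabla V|^2$. A unit-speed geodesic $\gamma$ of $\widetilde\Sigma$ satisfies $\gamma''=\gamma+k\nu$ with $|k|\le\lambda$. So along $\gamma$ we have $V''\ge V-\lambda\sqrt{V^2-1-V'^2}$. In particular,
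$$V''\ge(1-\lambda)V,\qquad V''\ge\frac{1+V'^2}{2V}.\tag{8}$$
Thus $V$ is convex, and it increases along geodesic rays from $o$.

Suppose $V_0\ge2$. Radial projection $\pi_x$ to the visual sphere of $x$ multiplies lengths by at most $(V^2-1)^{-1/2}\le3/(2V)$. By (8), this is at most $3(\arctan V')'$. For a ray $\gamma$ from $o$, it follows that
$$\operatorname{length}\pi_x\big(\gamma[s,\infty)\big)\le\min\Big\{\frac{3\pi}2,\ \frac3{(V\circ\gamma)'(s)}\Big\}.\tag{9}$$
Note that $\Lambda(\Gamma)$ lies in the closure of $\pi_x(\widetilde\Sigma)$.

Given $L\ge2$, call a point $\gamma(s)$ on a ray from $o$ *slow* if $(V\circ\gamma)'(s)\le L$. The slow points form an initial segment of each ray. On that segment, $V''\ge1/(2V_0+2Ls)$. So these segments have bounded length, and the set of slow points is compact.

**Lemma 3.** *There is $V_L\ge L$, depending only on $L$, with the following property. If $V_0\ge V_L$ and $s\ge1$, then no two slow points $\gamma_1(s),\gamma_2(s)$ are at distance exactly $1$.*

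*Proof.* Suppose $y_i=\gamma_i(s)$ are two such points, labelled so that $V_*:=V(y_1)\ge V(y_2)$. By convexity, $V\le V_*$ on the filled triangle $oy_1y_2$.

By Toponogov comparison with curvature $-2$, the angle $\theta$ at $y_1$ satisfies
$$\cos\theta\le\frac{\tanh(1/\sqrt2)}{\tanh\sqrt2},$$
so $\theta\ge\pi/4$. By the triangle inequality, $y_1$ is at distance at least $1/2$ from the opposite side. The triangle therefore contains a sector at $y_1$ of radius $1/2$ and angle $\pi/4$. Since the exponential map does not decrease distances, this sector contains a closed disc $B$ of radius $1/10$. Let $y_0$ be its center.

Let $y\in B$ and $\ell>0$.

- If $s\le\ell$, then $V(y)\ge V_0\ge V_*-L\ell$.
- If $s>\ell$, comparison with curvature $-1$ shows that $\gamma_1(s-\ell)$ is within $e^{-\ell}\sinh\frac12<e^{-\ell}$ of the segment $[o,y]$. Moreover, $V(\gamma_1(s-\ell))\ge V_*-L\ell$.

The function $\log V$ is $1$-Lipschitz, and $V$ increases along $[o,y]$. So in both cases
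$$V(y)\ge\exp(-e^{-\ell})\,(V_*-L\ell).$$

Fix $\eta$ with $0<\eta<\log\cosh\frac1{10\sqrt2}$. Choosing first $\ell$ and then $V_L$ large, we obtain $(1-\eta)V_*\le V\le V_*$ on $B$. Then $\Delta V=2V\ge V_*$ on $B$, so $V-V_*\psi_{y_0}$ is subharmonic by (7). This function is at least $(1-\eta)V_*$ at $y_0$ and less than $(1-\eta)V_*$ on $\partial B$, a contradiction. ∎

**Lemma 4.** *There is a universal $c_0\in(0,1)$ such that, seen from any $x\in\mathbb H^3$, the set $\Omega(\Gamma)$ contains a disc of visual radius $c_0$.*

*Proof.* **Points far from $\widetilde\Sigma$.** Suppose $V_0\ge V_L$. Divide the circle of directions at $o$ into $m$ closed arcs, so that two rays in the same arc are at distance less than $1$ up to time $1$. Since $K\ge-2$, the number $m$ can be taken universal.

In the $j$-th arc, choose a ray $\gamma_j$ with the longest slow segment. By Lemma 3 and continuity, every slow point $\gamma(s)$ in that arc is within distance $1$ of $\gamma_j(s)$. By (9), the part of any ray beyond its last slow point has visual length at most $3/L$.

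Hence $\Lambda(\Gamma)$ lies within visual distance $3/L+3/(2V_0)<5/L$ of the $m$ curves $\pi_x(\gamma_j)$. Each of these curves has length at most $3\pi/2$. Their $6/L$-neighborhood has area $O(m/L)$, which is less than $4\pi$ for a large universal $L$. Fix such an $L$. Then $\Omega(\Gamma)$ contains a disc of visual radius $1/L$.

**Points near $\widetilde\Sigma$.** Suppose $V_0<V_L$. Following the idea of [Sa], we look for a point of small curvature. There is a point $y$ with $d(o,y)\le2$ and $\lambda(y)\le1/2$. Otherwise $\log\lambda+2\psi_o$ would be superharmonic on the disc of radius $2$ about $o$, positive on its boundary and nonpositive at its center.

Choose $x'$ on the normal line at $y$ with $\cosh d_{\mathbb H^3}(x',y)=100$, and apply (8) and (9) with $x'$ in place of $x$. By Proposition 1, $\lambda<3/4$ within distance $1/10$ of $y$. So $V'(1/10)\ge5/2$ along every ray from $y$. Seen from $x'$, every such ray has visual length at most
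$$\frac3{2000}+\frac65<\frac\pi2 .$$
Thus $\Omega(\Gamma)$ contains a visual hemisphere of $x'$. The distance from $x$ to $x'$ is universally bounded, so the lemma follows. ∎

*Proof of Theorem B.* Let $B\subset S^2$ be a disc of radius $\rho\le1$. In the ball model, take $x$ at distance $\log(C/\rho)$ from the origin, on the ray toward the center of $B$. For a large universal $C$, the set $S^2\setminus B$ has visual diameter less than $c_0/2$ from $x$.

The disc given by Lemma 4 therefore contains a disc of visual radius $c_0/4$ lying in $B$. The spherical metric is at least $\rho/C$ times the visual metric of $x$. So this smaller disc contains a spherical disc of radius $c_0\rho/(4C)$. ∎

*Proof of Corollary C.* Fixed points of nontrivial elements of $\Gamma$ are dense in $\Lambda(\Gamma)$. Each of them is a limit of points of $\Lambda(\Gamma_n)$. Given a disc $B$, pass to a subsequence along which the discs in $B\cap\Omega(\Gamma_n)$ supplied by Theorem B converge. The open limit disc then misses $\Lambda(\Gamma)$.

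By Theorem A and (F3), $\mu_0(\mathbb H^3/\Gamma)\ge1-\frac49\kappa^4$. So (F1) gives $\delta(\Gamma)\le1+\frac23\kappa^2<2$. The critical exponent does not increase on passing to a subgroup, so (F2) and (F1) give the remaining assertions. ∎

## 6. Minimal fibers with principal curvatures close to one

We join totally geodesic thrice-punctured spheres by parabolic catenoids inside very wide cusps. We then perturb the result to a minimal surface and perform Dehn filling. Non-minimal surfaces with principal curvatures in $[-1,1]$ and accidental parabolics were constructed by Rubinstein [Ru]. Here the wide cusps make such a surface almost minimal.

Fix a closed surface $S$ of genus $g$. Constants in this section may depend on $g$, but not on the parameter $n$.

### Step 1. Cusped manifolds with wide cusps

We use a construction of Agol [Ag1, §2, Main Construction and the proof of the lemma following it]. Take a closed path in the pants graph of $S$ such that no curve belongs to all its vertices. For each move, remove the newly inserted curve from the corresponding level of $S\times S^1$.

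Agol shows that the resulting link complement has a complete hyperbolic metric of finite volume. It is glued from one *block* for each move, along totally geodesic thrice-punctured spheres, which we call *faces*. There are only two isometry types of block, made of one or two regular ideal octahedra. A block has a rank-one cusp for each of the two exchanged curves, and one for each boundary component of the subsurface supporting the move.

Fix a pants decomposition $P=\{c_1,\dots,c_k\}$, where $k=3g-3$. For each $i$, let $L_i$ be a path that starts at $P$, replaces $c_i$ by an elementary move, and then undoes this move. Let $N_n$ be the manifold associated with the closed path
$$L_1^nL_2^n\cdots L_k^n .$$

In the two model blocks, choose small disjoint cusp neighborhoods bounded by flat annuli of one common circumference. Let $w_0>0$ be the least width of these annuli. The neighborhoods fit together to form disjoint cusp neighborhoods in $N_n$.

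In upper half-space coordinates $(x,y,z)$, each cusp neighborhood is a quotient of $\{z\ge1\}$. The group is generated by a translation in the $y$-direction and a translation whose $x$-component $w$ is the sum of the widths of the contributing annuli. The faces meet this horoball in planes $x=\text{const}$, at least $w_0$ apart.

The initial vertex $P$ of the path gives $2g-2$ disjoint faces. Their ends go in pairs into $k$ distinct cusps, one for each $c_i$. The cusp of $c_i$ persists, cyclically, through every $L_j^n$ with $j\ne i$. For some $j\neq i$, the curves $c_i$ and $c_j$ lie on a common pair of pants. All $2n$ blocks of $L_j^n$ then contribute to the cusp of $c_i$. There are $2kn$ blocks in total, so this cusp has $2nw_0\le w\le Cn$.

The two ends entering this cusp cut its torus into two annuli. Choose the wider one, and choose coordinates in which it is $0\le x\le d$. Then
$$nw_0\le d\le w-w_0\le Cn.\tag{10}$$

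### Step 2. An almost minimal surface

Put
$$f(u)=\int_0^u\frac{s^2\,ds}{\sqrt{1-s^4}},\qquad h=\frac d{2f(1)} .$$
By (10), $h$ is comparable to $n$. The two graphs
$$x=hf(z/h),\qquad x=d-hf(z/h),\qquad0<z\le h,\tag{11}$$
together form the parabolic catenoid of do Carmo and Dajczer [dCD].

We check its properties directly. In Euclidean arclength, its profile solves
$$x'=\sin\theta,\qquad z'=\cos\theta,\qquad\theta'=2z/h^2,$$
with $\sin\theta=z^2/h^2$. So the surface is smooth, and its hyperbolic principal curvatures are $z\theta'-\sin\theta=z^2/h^2$ and $-\sin\theta=-z^2/h^2$. It is therefore minimal, with
$$\lambda=z^2/h^2\le1,\qquad G=4t(1-t).\tag{12}$$

All these catenoids are congruent, and every covariant derivative of their shape operator is bounded. For $z\ge h/2$ this follows from compactness modulo translations. For $z\le h/2$ it follows by rescaling the graphs (11) to height $1$.

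Fix a smooth function $\chi(z)\in[0,1]$ that is $0$ for $z\le2$ and $1$ for $z\ge3$. In each of the $k$ cusps, replace the two ends by (11), with $\chi(z)hf(z/h)$ in place of $hf(z/h)$. For large $n$, this produces a closed embedded surface $F_n\subset N_n$ of genus $g$. It has the following three properties.

**(a)** *The principal curvatures of $F_n$ lie in $[-1,1]$. Each covariant derivative of its shape operator is bounded independently of $n$. Its mean curvature is $O(n^{-2})$ in $C^1$.*

Indeed, $f(u)=u^3/3+O(u^7)$. So on $1\le z\le4$, the function $hf(z/h)$ and each of its derivatives are $O(n^{-2})$. Elsewhere $F_n$ is totally geodesic or part of a catenoid.

**(b)** *The normal exponential map of $F_n$ is an embedding up to distance $c_1/n$, for some $c_1>0$.*

By (a) and §2, the normal exponential map of each component of the preimage of $F_n$ in $\mathbb H^3$ is a diffeomorphism. So it suffices to show that distinct components are at distance at least a constant times $1/n$.

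Consider an arc of length less than $\log2$ joining two components. It either lies in one of the horoballs $\{z\ge1\}$ or avoids all the horoballs $\{z\ge2\}$.

In the first case, its endpoints lie in different slabs $jw\le x\le jw+d$, $j\in\mathbb Z$, at heights at most $h$. By (10), its length is at least $2\operatorname{arsinh}(w_0/2h)$.

In the second case, it joins distinct lifts of faces. Its length is then bounded below by a positive constant, because the two truncated model blocks are compact.

**(c)** *Let $\mathcal L=\Delta+|A|^2-2$ on $F_n$, and let $\varphi=2+\frac12|A|^2$. Then $2\le\varphi\le3$ and $\mathcal L\varphi\le-1$.*

On the totally geodesic part, $\mathcal L\varphi=-4$. On the transition regions, $\mathcal L\varphi=-4+o(1)$. On the catenoids, (2) and (12) give $\Delta t=12t-20t^2$. So there
$$\mathcal L\varphi=-4+14t-18t^2\le-4+\tfrac{49}{18}<-1 .$$

### Step 3. Perturbation to a minimal surface

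We measure Hölder norms, of exponent $1/2$, on unit balls in the universal cover of $F_n$. By (a), these covers have uniformly bounded geometry.

Suppose $|\mathcal Lu|\le1$. Then $\mathcal L(\varphi\pm u)\le0$ by (c). The maximum principle applied to $(\varphi\pm u)/\varphi$ gives $|u|\le\varphi\le3$. So the self-adjoint elliptic operator $\mathcal L$ is invertible, and Schauder estimates give
$$\|u\|_{C^{2,1/2}}\le C\|\mathcal Lu\|_{C^{0,1/2}}$$
with $C$ independent of $n$.

With the appropriate sign convention, the mean curvature of the normal graph of $u$ is $H_n+\mathcal Lu+\mathcal R(u)$. Here $H_n$ is the mean curvature of $F_n$, and $\mathcal R(0)=0$. By (a), for $u_1,u_2$ in a small ball of fixed radius,
$$\|\mathcal R(u_1)-\mathcal R(u_2)\|_{C^{0,1/2}}\le C\big(\|u_1\|_{C^{2,1/2}}+\|u_2\|_{C^{2,1/2}}\big)\|u_1-u_2\|_{C^{2,1/2}} .$$
For large $n$, the map $u\mapsto-\mathcal L^{-1}(H_n+\mathcal R(u))$ is therefore a contraction of a ball of radius $C'n^{-2}$ in $C^{2,1/2}$. The graph of its fixed point is a smooth minimal surface $\Sigma_n$.

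By (b), $\Sigma_n$ is embedded and isotopic to $F_n$. Its principal curvatures are at most $1+O(n^{-2})$ in absolute value.

Since $\mathcal L\varphi\le-\varphi/3$, the lowest eigenvalue of $-\mathcal L$ is at least $1/3$. The metric and the function $|A|^2$ of $\Sigma_n$ differ from those of $F_n$ by $O(n^{-2})$. Comparing Rayleigh quotients shows that $\Sigma_n$ is strictly stable for large $n$.

Fix $n$ so large that all of this holds and the principal curvatures of $\Sigma_n$ lie in $(-1-\varepsilon,1+\varepsilon)$.

### Step 4. Dehn filling

By the implicit function theorem, a closed, embedded, strictly stable minimal surface persists under sufficiently small smooth changes of the ambient metric near it (compare the appendix of [FV]). The new surface is smoothly close to the old one. In particular, it is embedded and strictly stable, and it satisfies the same strict curvature bound.

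In $S\times S^1$, slide the link components corresponding to the initial curves $c_1,\dots,c_k$ vertically into the initial level. This is possible because each is disjoint from all the curves inserted in between. The chosen faces become the complementary pairs of pants in that level.

Each annulus added in Step 2 passes either above or below its curve. So, after moving each $c_i$ slightly down or up, $F_n$ is a level surface disjoint from the link. Every link component still lies in a level surface.

Perform $1/j$ surgery on every link component, using the framing given by its level surface. Each surgery amounts to cutting along that level and regluing by a power of a Dehn twist. The resulting closed manifold $M_j$ therefore fibers over the circle, with $F_n$ as a fiber.

By Thurston's hyperbolic Dehn surgery theorem [Th], $M_j$ is hyperbolic for large $j$. After isotopy, its metric converges smoothly to that of $N_n$ on compact subsets of $N_n$. So $\Sigma_n$ persists in $M_j$ for large $j$. This proves part 1 of Theorem D.

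For part 2, let $\Gamma$ be the fiber group of such an $M_j$. It is doubly degenerate, and the minimal fiber lifts to $\mathbb H^3/\Gamma$. The fiber group of a closed hyperbolic mapping torus is the algebraic and geometric limit of a sequence of quasi-Fuchsian groups $\Gamma_m$ [Mc, Chapter 3].

By geometric convergence, the minimal surface persists in $\mathbb H^3/\Gamma_m$ for large $m$. By algebraic convergence, its inclusion is a homotopy equivalence. Hence $\Gamma_m\in\mathcal A(1+\varepsilon)$.

Finally, $\mathbb H^3/\Gamma$ is an infinite cyclic cover of a closed manifold, so cutoff functions give $\mu_0(\mathbb H^3/\Gamma)=0$. By (F3), $\mu_0(\mathbb H^3/\Gamma_m)\to0$. By (F1), $\dim_H\Lambda(\Gamma_m)\to2$. ∎
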